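\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Asymptotic Schur orthogonality]
{Asymptotic Schur orthogonality and the Strichartz conjecture for homogeneous vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E46, 22E50, 43A85}
\keywords{tempered representation, Plancherel measure, Poisson transform, homogeneous vector bundle}

\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

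\begin{abstract}
We prove the conjecture of Kazhdan and Yom Din that every irreducible tempered representation of a semisimple group over a local field satisfies asymptotic Schur orthogonality, and we express the growth exponent and the constant by the Plancherel density. We deduce Strichartz's conjectures on Poisson transforms for every homogeneous vector bundle over every Riemannian symmetric space of the noncompact type, including the spectra of lower dimensions.
\end{abstract}

\maketitle

\section{Introduction}

The Plancherel theorem decomposes the square integrable sections of a homogeneous vector bundle over a noncompact symmetric space $G/K$ into eigensections of the invariant differential operators. For the trivial bundle there is one series of eigenfunctions, with density $|c(\lambda)|^{-2}$. Other bundles may also carry spectra of lower dimensions. Oda and Shimeno \cite{OS} found such a spectrum for a small $K$-type of the split group of type $G_2$ and computed its density by residue calculus.

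A direct integral says nothing about an individual point of the continuous spectrum, so two basic questions remain. Which solutions of the differential equations at a given point take part in the decomposition? How is the Plancherel density at that point read off from them? For a discrete series representation the answers are square integrability and Schur orthogonality.

Two conjectures propose answers for the continuous spectrum. For functions on a space $G/K$ of rank $r$, Strichartz \cite{St} conjectured that the Poisson transforms of $L^2$ boundary data with a regular real parameter are exactly the joint eigenfunctions whose squared $L^2$ norm on balls of radius $R$ is $O(R^r)$. He also conjectured a matching description of $L^2(G/K)$. This was settled by Ionescu \cite{I} in rank one and by Kaizuka \cite{Ka1} in general; singular parameters are treated in \cite{Ka2}. For vector bundles it is known in particular cases, such as line bundles over noncompact complex Grassmannians and certain bundles over hyperbolic spaces (cf.\ \cite{BIO,BK,BO}).

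Kazhdan and Yom Din \cite{KY} conjectured that every irreducible tempered representation $\pi$ of a semisimple group over a local field admits $d_\pi\in\mathbb Z_{\ge0}$ and $\kappa_\pi>0$ such that
\begin{equation}\label{eq:schur}
\lim_{R\to\infty}\frac1{R^{d_\pi}}\int_{B_R}\ip{\pi(g)v_1}{v_2}\overline{\ip{\pi(g)v_3}{v_4}}\,dg
=\kappa_\pi\ip{v_1}{v_3}\overline{\ip{v_2}{v_4}}
\end{equation}
for \emph{all} vectors $v_j$ of the Hilbert space. Here $B_R$ is a ball of radius $R$ in $G$. They verified this for a special class of representations, for $SL_2(\mathbb R)$, and for $PGL_2$ over $p$-adic fields with $p$ odd. For $K$-finite vectors it is proved in \cite{KY} and by Aubert and La~Rosa \cite{AL}. The obstacle to going further is that asymptotic expansions of matrix coefficients are not uniform in the $K$-types. To our knowledge, neither \eqref{eq:schur} nor the vector bundle form of Strichartz's conjectures has been proved in general.

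In this paper we prove both. We establish \eqref{eq:schur} for all tempered representations over all local fields and give formulas for $d_\pi$ and $\kappa_\pi$ (Theorem~\ref{thm:main}). The exponent is the dimension of the series containing $\pi$ plus the order of vanishing of the Plancherel density at $\pi$. The constant is an explicit multiple of the reciprocal of the leading coefficient of that density. We then characterize the Poisson transforms of $L^2$ data for every $K$-type at every point of the spectrum (Theorem~\ref{thm:range}), and obtain the Plancherel formula in Strichartz's form (Theorem~\ref{thm:planch}).

We do not try to make the asymptotic expansions uniform. Instead we regard the integral over $B_R$ as the value of an extremal problem, which the Plancherel theorem turns into a problem on functions of exponential type. This gives an upper bound for all vectors at once, with a sharp constant. A matching lower bound is then needed only for $K$-finite vectors and only on a part of $B_R$, where Harish-Chandra's constant term supplies it. The extremal argument is modeled on the theory of Christoffel functions (cf.\ \cite{MNT}). For functions on $G/K$, the idea of combining the Plancherel theorem with the support property of the Radon transform appears in work of Anker \cite{An} and Kaizuka \cite{Ka1}.

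The sections are arranged as follows. Section~2 collects the results of Harish-Chandra that we use. In Section~3 we prove \eqref{eq:schur}. In Section~4 we treat homogeneous vector bundles. In Section~5 we work out the bundle studied in \cite{OS}.

\section{Tempered representations}

The results in this section are known. We refer to \cite{HC} and \cite[Ch.~12, 13]{Wal} in the archimedean case, and to \cite{Si} and \cite{Wd} in the non-archimedean case.

\subsection{Notation}\label{ss:not}
Let $G$ be either the group of rational points of a connected semisimple group over a local field, or a connected real semisimple Lie group with finite center. Fix a Haar measure $dg$, a minimal parabolic subgroup $P_0=L_0N_0$, and a maximal compact subgroup $K$ in good position relative to $L_0$ (special in the non-archimedean case). We give $K$ total mass one. Let $\fa$ be the real vector space attached to the split center of $L_0$, and $W$ the Weyl group. We identify $\fa$ with its dual by a $W$-invariant inner product.

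For a standard parabolic subgroup $P=LN$ we have a subspace $\fa_L\subset\fa$ and the usual homomorphism $H_L:L\to\fa_L$. Put $H_P(nlk)=H_L(l)$ for $n\in N$, $l\in L$, $k\in K$. Let $\delta_P$ denote the modulus character, $\varSigma_P$ the set of reduced roots of $\fa_L$ in $N$, and $\fa_P^+\subset\fa_L$ the open chamber. Let $dH$ be the Euclidean measure on $\fa_L$. We normalize $d\lambda$ on $\fa_L$ so that
\[
\hat h(\lambda)=\int_{\fa_L}h(H)e^{i\ip\lambda H}dH
\]
defines a unitary operator.

In the archimedean case put $A_L=\exp\fa_L$. Otherwise let $A_L$ be a subgroup of the split center of $L$ that $H_L$ maps isomorphically onto a lattice in $\fa_L$. We identify $A_L$ with its image in $\fa_L$. Its Haar measure $da$ is $dH$ in the first case, and the counting measure times the covolume in the second.

Fix a $W$-invariant norm on $\fa$ with closed unit ball $\cC$, and put $\cC_L=\cC\cap\fa_L$. Let $Y(g)\in\overline{\fa_{P_0}^+}$ be the Cartan projection of $g\in G$, let $|g|$ be its norm, and put
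\[
B_R=\{g\in G\mid |g|\le R\}.
\]
The orthogonal projection onto $\fa_L$ is the average over the Weyl group of $L$, so it maps $\cC$ onto $\cC_L$. By the convexity theorem (\cite{Ko}, \cite[4.4.4]{BT}), $H_{P_0}(g)$ lies in the convex hull of $WY(g)$. Hence
\begin{equation}\label{eq:convex}
|g^{-1}|=|g|,\qquad |gh|\le|g|+|h|,\qquad H_P(kg)\in|g|\,\cC_L\quad(k\in K).
\end{equation}
We write $\|T\|_2$ for the Hilbert--Schmidt norm of an operator, and $\|f\|$ for the norm of $f\in L^2(G)$.

\subsection{Plancherel density}\label{ss:dens}
Fix $P=LN$ and an irreducible unitary representation $\sigma$ of $L$ that is square integrable modulo $A_L$. Put $r=\dim\fa_L$. For $\lambda\in\fa_L$, let $I_\lambda$ be unitarily induced from $\sigma_\lambda=\sigma\otimes e^{i\ip\lambda{H_L}}$. In the compact picture all $I_\lambda$ act on one Hilbert space $\cH$, with finite $K$-multiplicities, and
\begin{equation}\label{eq:compact}
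(I_\lambda(g)v)(k)=e^{i\ip\lambda{H_P(kg)}}(I_0(g)v)(k).
\end{equation}
Every irreducible tempered representation is a direct summand of $I_0$ for a pair $(L,\sigma)$ that is unique up to conjugacy. Note that $\sigma$ need not be trivial on $A_L$. For an operator $T$ of finite rank on $\cH$ put
\[
c_{T,\lambda}(g)=\tr(TI_\lambda(g)).
\]

Let $W(L,L')$ be the set of isometries of $\fa_L$ onto $\fa_{L'}$ induced by $W$, and put
\[
W_\sigma=\{u\in W(L,L)\mid u\sigma\simeq\sigma\}.
\]
By \emph{generic} we mean outside a locally finite union of proper affine subspaces. For generic $\lambda$ the representation $I_\lambda$ is irreducible, and $I_\lambda\simeq I_{\lambda'}$ if and only if $\sigma_\lambda$ and $\sigma_{\lambda'}$ are conjugate under $W(L,L)$. Near a generic point, $\lambda$ is thus a coordinate on the tempered dual, in which the Plancherel measure is $\mu(\lambda)d\lambda$. Counting the parameters that give the same representation, we get from the Plancherel theorem
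\begin{align}
\int_{|\lambda|\le\varepsilon}\|I_\lambda(f)\|_2^2\,\mu(\lambda)d\lambda&\le\#W_\sigma\,\|f\|^2,\label{eq:pl1}\\
\int_{|\lambda-\nu|\le1}\|I_\lambda(f)\|_2^2\,\mu(\lambda)d\lambda&\le C\|f\|^2\qquad(\nu\in\fa_L)\label{eq:pl2}
\end{align}
for small $\varepsilon>0$ and all $f\in L^1(G)\cap L^2(G)$. In the archimedean case \eqref{eq:pl2} holds with the integral taken over all of $\fa_L$.

By Harish-Chandra's product formula, $\mu(\lambda)$ is a positive multiple of $\prod_{\alpha\in\varSigma_P}\mu_\alpha(\ip\alpha\lambda)$. Each $\mu_\alpha$ is a nonnegative real analytic function on $\mathbb R$ whose zeros are double. In the non-archimedean case it is periodic. In the archimedean case his explicit formula shows that $\mu_\alpha(t)$ lies between two positive multiples of $w_\alpha(t-t_\alpha)$, where
\begin{equation}\label{eq:w}
w_\alpha(t)=|t|^{a_\alpha}(1+|t|)^{b_\alpha-a_\alpha},\qquad a_\alpha\in\{0,2\},\quad b_\alpha\ge0 .
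\end{equation}
Here $t_\alpha\in\mathbb R$, and $t_\alpha=0$ if $\sigma$ is trivial on $A_L$.

Define
\[
\varpi(\lambda)=\prod_{\alpha\in\varSigma_P,\ \mu_\alpha(0)=0}\ip\alpha\lambda,\qquad
m=\deg\varpi,\qquad
\mu^*=\lim_{\lambda\to0}\frac{\mu(\lambda)}{\varpi(\lambda)^2}>0 .
\]
Since $\mu$ is $W_\sigma$-invariant, $\varpi(u\lambda)=\epsilon(u)\varpi(\lambda)$ for $u\in W_\sigma$, with $\epsilon(u)=\pm1$. Let $\partial(\varpi)$ be the constant coefficient differential operator attached to $\varpi$, and let $[\varpi]$ denote the positive number $\partial(\varpi)\varpi$. The two quantities that will appear in our formulas are
\begin{equation}\label{eq:dk}
d=r+2m,\qquad
\kappa=\frac{\#W_\sigma}{\mu^*\,[\varpi]^2}\int_{\cC_L}\varpi(H)^2dH .
\end{equation}
If $\mu(0)\neq0$ and $W_\sigma$ is trivial, then $d=r$ and $\kappa=\vol(\cC_L)/\mu(0)$. If $L=G$, then $d=0$ and $\kappa^{-1}$ is the formal degree.

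\subsection{Constant terms}
Let $Q=L'N'$ be a standard parabolic subgroup with $W(L,L')\ne\emptyset$. By the integration formula for the Cartan decomposition, $L'$ has a unique Haar measure $dl$ with the following property. Let $\Omega\subset L'$ be compact, and let $S$ be a $(K\cap L')$-bi-invariant Borel subset of
$\Omega\cdot\{a\in A_{L'}\mid\ip\alpha a\ge t\text{ for all }\alpha\in\varSigma_Q\}$. Then
\begin{equation}\label{eq:cartan}
\int_{KSK}\phi(g)dg=(1+o(1))\int_{K\times S\times K}\phi(k_1lk_2)\delta_Q(l)\,dk_1\,dl\,dk_2
\end{equation}
as $t\to\infty$, uniformly in $S$ and in $\phi\ge0$. We give $L'/A_{L'}$ the quotient measure.

Let $\mathcal T$ be the space of operators on a finite sum of $K$-isotypic subspaces of $\cH$, extended by zero. Operators lying in such a space are called $K$-finite. For $T\in\mathcal T$, let $l\mapsto c^Q_{T,\lambda}(k_1,l,k_2)$ be the constant term of $g\mapsto c_{T,\lambda}(k_1gk_2)$ in the direction of $\fa_Q^+$. In the non-archimedean case this means the weak constant term. It depends only on the function $c_{T,\lambda}$.

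\begin{thm}[Harish-Chandra; \cite{HC}, \cite{Wd}]\label{thm:HC}\leavevmode
\begin{enumerate}
\item $c^Q_{T,\lambda}(k_1,l,k_2)$ is continuous in $\lambda\in\fa_L$. For each $\lambda$,
\[
\delta_Q(la)^{1/2}c_{T,\lambda}(k_1lak_2)-c^Q_{T,\lambda}(k_1,la,k_2)\longrightarrow0
\]
as $a\in A_{L'}$ tends to infinity in a closed subcone of $\fa_Q^+\cup\{0\}$, uniformly for $(k_1,l,k_2)$ in compact sets.
\item For generic $\lambda$,
\[
c^Q_{T,\lambda}(k_1,l,k_2)=\sum_{s\in W(L,L')}e^{i\ip{s\lambda}{H_{L'}(l)}}\psi_s(\lambda,T)(k_1,l,k_2).
\]
Here $\psi_s(\lambda,T)$ is linear in $T$ and lies in a fixed finite-dimensional space of bounded continuous functions that are matrix coefficients of $s\sigma$ in the variable $l$. It becomes holomorphic near $\lambda=0$ after multiplication by a power of $\prod_{\alpha\in\varSigma_P}\ip\alpha\lambda$.
\item For generic $\lambda$,
\[
\int_{K\times(L'/A_{L'})\times K}|\psi_s(\lambda,T)|^2=\mu(\lambda)^{-1}\|T\|_2^2 .
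\]
\end{enumerate}
\end{thm}

Statement (3) combines the Maass--Selberg relations with the Plancherel formula. As its constant matters here, we comment on the normalization. Let $\deg\sigma$ be the formal degree, and $j(\lambda)$ the scalar obtained by composing the standard intertwining operators from $P$ to the opposite parabolic subgroup and back. With the measures of \cite{Wd} and its constant $\gamma=\gamma(G|L)$, the density is $\mu=\gamma\deg\sigma\, j^{-1}$, the constant term carries a factor $\gamma^{-1}$, and our $dl$ is $\gamma$ times the measure used there. So the integral in (3) is $\gamma\cdot\gamma^{-2}j\,(\deg\sigma)^{-1}\|T\|_2^2$. The same computation applies to real groups, where it is customary to arrange $\gamma=1$. For the spherical principal series, (3) is the familiar identity $\mu=|c|^{-2}$.

\section{Asymptotic Schur orthogonality}

We keep the pair $(L,\sigma)$ and the notation \eqref{eq:dk}. If $r=0$, both lemmas below are instances of ordinary Schur orthogonality, so in their proofs we assume $r>0$. Fix $\beta\in C_c^\infty(\fa_L)$ with support in $\cC_L$, $\beta\ge0$, and $\int\beta\,dH=1$.

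\subsection{Upper bound}
Let $T$ have finite rank and let $f\in L^2(G)$ be supported in $B_R$. Put
\begin{equation}\label{eq:F}
F(\lambda)=\int_Gf(g)c_{T,\lambda}(g)dg=\tr(TI_\lambda(f)).
\end{equation}
By \eqref{eq:compact},
\[
\ip{I_\lambda(f)v}{w}=\int_{B_R}\int_Ke^{i\ip\lambda{H_P(kg)}}f(g)\ip{(I_0(g)v)(k)}{w(k)}\,dk\,dg ,
\]
and the integral converges absolutely. In view of \eqref{eq:convex}, \emph{$F$ is the Fourier transform of a finite measure supported in $R\,\cC_L$}. Moreover,
\begin{equation}\label{eq:FHS}
|F(\lambda)|\le\|T\|_2\|I_\lambda(f)\|_2\qquad(\lambda\in\fa_L).
\end{equation}

\begin{lem}\label{lem:upper}
For every $T$ of finite rank we have
\[
\int_{B_R}|c_{T,0}(g)|^2dg\le(\kappa+o(1))R^d\|T\|_2^2\qquad(R\to\infty),
\]
where $o(1)$ is independent of $T$.
\end{lem}

\begin{proof}
In the archimedean case put $q_\alpha(t)=(t-t_\alpha)^{a_\alpha/2}$. In the non-archimedean case let $q_\alpha$ be a trigonometric polynomial, with a period in common with $\mu_\alpha$, whose real zeros are simple and are those of $\mu_\alpha$. Let $q(\lambda)$ be the multiple of $\prod_\alpha q_\alpha(\ip\alpha\lambda)$ for which the smooth function $q/\varpi$ equals $1$ at the origin. Then $q$ is the Fourier transform of a distribution supported in $c_0\,\cC_L$ for some $c_0$, and for some $C$ and $M$ we have
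\begin{equation}\label{eq:q}
|q(\lambda)|^2\le C(1+|\lambda|)^M\mu(\lambda),\qquad
\lim_{\lambda\to0}\frac{|q(\lambda)|^2}{\mu(\lambda)}=\frac1{\mu^*}.
\end{equation}

Let $R\ge1$, take $f$ and $F$ as in \eqref{eq:F}, and put
\[
\Phi(\lambda)=q(\lambda)\,\hat\beta(\sqrt R\,\lambda)\,F(\lambda).
\]
Then $\Phi=\hat h$ for a smooth function $h$ supported in $R'\cC_L$, where $R'=R+\sqrt R+c_0$. Also $\Phi$ is the product of the homogeneous polynomial $\varpi$ with a smooth function whose value at $0$ is $F(0)$. Hence
\[
[\varpi]F(0)=(\partial(\varpi)\Phi)(0)=i^m\int_{R'\cC_L}\varpi(H)h(H)dH .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
[\varpi]^2|F(0)|^2\le(R')^d\int_{\cC_L}\varpi(H)^2dH\int_{\fa_L}|\Phi(\lambda)|^2d\lambda .
\end{equation}

Let $\eta>0$. By \eqref{eq:q} we can choose $\varepsilon$ so that \eqref{eq:pl1} holds and $|q|^2\le(1+\eta)\mu/\mu^*$ for $|\lambda|\le\varepsilon$. Note that $|\hat\beta|\le1$ on $\fa_L$. For $|\lambda|\ge\varepsilon$, the rapid decrease of $\hat\beta$ and \eqref{eq:q} give
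\[
|q(\lambda)\hat\beta(\sqrt R\,\lambda)|^2\le C_\varepsilon R^{-1}(1+|\lambda|)^{-r-1}\mu(\lambda).
\]
We apply \eqref{eq:pl1} to the first region and \eqref{eq:pl2} to a covering of the second by unit balls centered on a lattice. With \eqref{eq:FHS} this yields
\[
\int_{\fa_L}|\Phi|^2d\lambda\le\Bigl((1+\eta)\frac{\#W_\sigma}{\mu^*}+\frac{C'_\varepsilon}R\Bigr)\|T\|_2^2\|f\|^2 .
\]
Since $\eta$ is arbitrary and $R'/R\to1$, \eqref{eq:CS} shows that
\[
|F(0)|^2\le(\kappa+o(1))R^d\|T\|_2^2\|f\|^2,
\]
uniformly in $T$ and $f$. Now take for $f$ the restriction of $\overline{c_{T,0}}$ to $B_R$.
\end{proof}

\subsection{Lower bound}

\begin{lem}\label{lem:lower}
Suppose that $T$ is $K$-finite and commutes with every bounded self-intertwining operator of $I_0$. Then
\[
\liminf_{R\to\infty}R^{-d}\int_{B_R}|c_{T,0}(g)|^2dg\ge\kappa\|T\|_2^2 .
\]
\end{lem}

\begin{proof}
Choose $\mathcal T$ containing $T$, and let $Q=L'N'$ be as in Theorem~\ref{thm:HC}. We first find the leading part of $c^Q_{T,0}$.

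For $T'\in\mathcal T$ put $\Psi_s(\lambda,T')=\varpi(\lambda)\psi_s(\lambda,T')$. By Theorem~\ref{thm:HC}\,(3), this is bounded for generic real $\lambda$ near $0$. By (2), its only possible poles there lie along real hyperplanes. So it is holomorphic near $0$. Write $\Psi_s=\Psi_s(0,T)$. Then
\begin{equation}\label{eq:norm}
\int_{K\times(L'/A_{L'})\times K}|\Psi_s|^2=\|T\|_2^2/\mu^* .
\end{equation}
At each point $(k_1,l,k_2)$ we have
\[
\varpi(\lambda)c^Q_{T,\lambda}=\sum_se^{i\ip{s\lambda}{H_{L'}(l)}}\Psi_s(\lambda,T).
\]
As $c^Q_{T,\lambda}$ is continuous in $\lambda$, the Taylor component of degree $m$ of the right hand side is $\varpi(\lambda)c^Q_{T,0}$. Applying $\partial(\varpi)$ at $\lambda=0$, we get
\begin{equation}\label{eq:lead}
[\varpi]\,c^Q_{T,0}=i^m\sum_s\varpi(s^{-1}H_{L'}(l))\Psi_s+\cdots,
\end{equation}
where the dots stand for a finite sum of bounded functions multiplied by polynomials in $H_{L'}(l)$ of degree less than $m$.

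Next we show that
\begin{equation}\label{eq:coh}
\varpi((su)^{-1}H)\,\Psi_{su}=\varpi(s^{-1}H)\,\Psi_s\qquad(u\in W_\sigma,\ H\in\fa_{L'}).
\end{equation}
Let $\omega_s$ be the unitary character by which $A_{L'}$ acts in $s\sigma$, so that $\omega_{su}=\omega_s$. Choose generic $\lambda_n\to0$ such that, for each $n$, the characters $\omega_se^{is\lambda_n}$ $(s\in W(L,L'))$ of $A_{L'}$ are distinct. There are unitary operators $J_n$ with $J_nI_{\lambda_n}(g)=I_{u\lambda_n}(g)J_n$. They preserve the $K$-isotypic subspaces, which are finite-dimensional. Passing to a subsequence, we may assume that they converge strongly to a unitary operator $J$. By \eqref{eq:compact}, $J$ commutes with $I_0$. Hence $T_n=J_nTJ_n^{-1}$ tends to $T$ in $\mathcal T$.

Now $c_{T,\lambda_n}=c_{T_n,u\lambda_n}$. Comparing the $A_{L'}$-eigencomponents of the constant terms gives $\psi_{su}(\lambda_n,T)=\psi_s(u\lambda_n,T_n)$. Multiplying by $\varpi(\lambda_n)$ and taking the limit, we obtain $\Psi_{su}=\epsilon(u)\Psi_s$. This proves \eqref{eq:coh}.

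We now integrate. Let $D$ be a finite union of closed cubes contained in the interior of $\fa_Q^+\cap\cC_{L'}$. Let $\Omega$ be a relatively compact Borel subset of a fundamental domain for $A_{L'}$ in $L'$. Put
\[
S_R=\Omega\cdot(A_{L'}\cap RD).
\]
The Cartan projection of $S_R$ stays within a bounded distance of $RD$. So for large $R$ we have $KS_RK\subset B_R$, and the sets $KS_RK$ belonging to different $Q$ are disjoint. By Theorem~\ref{thm:HC}\,(1) and \eqref{eq:lead},
\[
R^{-m}\delta_Q(la)^{1/2}c_{T,0}(k_1lak_2)
=\frac{i^m}{[\varpi]}\sum_s\varpi(s^{-1}a/R)\,\omega_s(a)\Psi_s(k_1,l,k_2)+o(1),
\]
uniformly for $k_1,k_2\in K$, $l\in\Omega$, and $a\in A_{L'}\cap RD$. For a polynomial $p$ and a unitary character $\omega$ of $A_{L'}$, the quantity
\[
R^{-r}\int_{A_{L'}\cap RD}p(a/R)\omega(a)\,da
\]
tends to $\int_Dp\,dH$ if $\omega$ is trivial, and to $0$ otherwise. We apply \eqref{eq:cartan} to the $(K\cap L')$-bi-invariant hull of $S_R$ and keep only the integral over $S_R$. This gives
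\begin{multline*}
\liminf_{R\to\infty}R^{-d}\int_{KS_RK}|c_{T,0}|^2dg\\
\ge\frac1{[\varpi]^2}\sum_{\omega_s=\omega_{s'}}\int_D\varpi(s^{-1}H)\varpi(s'^{-1}H)dH\int_{K\times\Omega\times K}\Psi_s\overline{\Psi_{s'}} .
\end{multline*}

Add these inequalities over $Q$. Then let each $\Omega$ exhaust the fundamental domain, and each $D$ the interior of $\fa_Q^+\cap\cC_{L'}$. If $s'\notin sW_\sigma$, then $s\sigma\not\simeq s'\sigma$, and the term indexed by $(s,s')$ vanishes in the limit by Schur orthogonality on $L'/A_{L'}$. The remaining terms are evaluated by \eqref{eq:coh} and \eqref{eq:norm}. We obtain
\[
\liminf_{R\to\infty}R^{-d}\int_{B_R}|c_{T,0}|^2dg
\ge\frac{\#W_\sigma\|T\|_2^2}{\mu^*[\varpi]^2}\sum_Q\sum_{s\in W(L,L')}\int_{\fa_Q^+\cap\cC_{L'}}\varpi(s^{-1}H)^2dH .
\]
The cones $s^{-1}\fa_Q^+$ are the chambers of $\fa_L$, each occurring once. Hence the double sum equals $\int_{\cC_L}\varpi^2dH$.
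\end{proof}

\subsection{Orthogonality relations}
The constants in the two lemmas agree, and this gives our first main result.

\begin{thm}\label{thm:main}
Let $(\pi,\cH_\pi)$ be an irreducible tempered representation of $G$. Choose $(L,\sigma)$ so that $\pi$ occurs in $I_0$, say with multiplicity $n_\pi$, and put
\[
d_\pi=\dim\fa_L+2\deg\varpi,\qquad
\kappa_\pi=\frac{\#W_\sigma}{n_\pi\,\mu^*\,[\varpi]^2}\int_{\cC_L}\varpi(H)^2dH .
\]
\begin{enumerate}
\item Uniformly for all operators $T$ of finite rank on $\cH_\pi$,
\[
\int_{B_R}|\tr(T\pi(g))|^2dg\le(\kappa_\pi+o(1))R^{d_\pi}\|T\|_2^2\qquad(R\to\infty).
\]
\item The relation \eqref{eq:schur} holds for all $v_1,v_2,v_3,v_4\in\cH_\pi$.
\item If $\pi'$ is an irreducible tempered representation not equivalent to $\pi$, then for all $v_1,v_2\in\cH_\pi$ and $v_3,v_4\in\cH_{\pi'}$,
\[
\lim_{R\to\infty}R^{-(d_\pi+d_{\pi'})/2}\int_{B_R}\ip{\pi(g)v_1}{v_2}\overline{\ip{\pi'(g)v_3}{v_4}}\,dg=0 .
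\]
\end{enumerate}
\end{thm}

\begin{proof}
Write the $\pi$-isotypic subspace of $\cH$ as $\cH_\pi\otimes\mathbb C^{n_\pi}$. Let $\tilde T$ be $n_\pi^{-1}T\otimes1$ on this subspace and zero on its complement. Then
\[
c_{\tilde T,0}(g)=\tr(T\pi(g)),\qquad\|\tilde T\|_2^2=\|T\|_2^2/n_\pi,
\]
and $\tilde T$ commutes with the self-intertwining operators of $I_0$. Thus (1) follows from Lemma~\ref{lem:upper}. Together with Lemma~\ref{lem:lower}, it gives
\begin{equation}\label{eq:limT}
\lim_{R\to\infty}R^{-d_\pi}\int_{B_R}|\tr(T\pi(g))|^2dg=\kappa_\pi\|T\|_2^2
\end{equation}
for $K$-finite $T$. By (1) and density, \eqref{eq:limT} holds for every $T$ of finite rank. Polarization gives (2).

For (3), consider the sesquilinear forms
\[
(T,T')\longmapsto R^{-(d_\pi+d_{\pi'})/2}\int_{B_R}\tr(T\pi(g))\,\overline{\tr(T'\pi'(g))}\,dg .
\]
By (1) they are uniformly bounded in the Hilbert--Schmidt norms for large $R$. For $x,y\in G$ and $c=|x|+|y|$, the set $xB_Ry$ lies between $B_{R-c}$ and $B_{R+c}$. By \eqref{eq:limT} and the Cauchy--Schwarz inequality, subsets of $B_{R+c}\setminus B_{R-c}$ contribute $o(1)$. So every weak limit point of these forms is $G\times G$-invariant. It is zero, because $\pi\otimes\bar\pi$ and $\pi'\otimes\bar\pi'$ are inequivalent irreducible representations of $G\times G$.
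\end{proof}

In \cite{KY} the balls are defined by the function $\log\max(\|\Ad g\|,\|\Ad g^{-1}\|)$. If the norm on $\fa$ is the maximum of the absolute values of the roots, this function differs from $|g|$ by a bounded amount. As in the proof of (3), such a difference does not affect the limit. Thus Theorem~\ref{thm:main} proves the conjecture of Kazhdan and Yom Din.

The next formula extends Harish-Chandra's integral formula for discrete series characters. Its non-archimedean case for smooth vectors is in \cite{KY}.

\begin{cor}
For every unit vector $v\in\cH_\pi$, the character of $\pi$ is given as a distribution by
\[
\Theta_\pi(x)=\lim_{R\to\infty}\frac1{\kappa_\pi R^{d_\pi}}\int_{B_R}\ip{\pi(g^{-1}xg)v}{v}\,dg .
\]
\end{cor}

\begin{proof}
For $f\in C_c^\infty(G)$ the operator $\pi(f)$ is of trace class. Write $\pi(f)=\sum_js_j\ip{\,\cdot\,}{e_j}e_j'$ with unit vectors $e_j,e'_j$ and $\sum_j|s_j|<\infty$. Insert this in $\ip{\pi(f)\pi(g)v}{\pi(g)v}$. By Theorem~\ref{thm:main}\,(1) the limit may be taken term by term, and by (2) it equals $\sum_js_j\ip{e'_j}{e_j}=\tr\pi(f)$.
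\end{proof}

\section{Homogeneous vector bundles}

From now on $G$ is a connected real semisimple Lie group with finite center and Lie algebra $\mathfrak g$. We use the Killing form for both the inner product and the norm on $\fa$, so that $B_R/K$ is a geodesic ball. Let $(\tau,V)$ be any irreducible unitary representation of $K$. Sections of the associated bundle over $G/K$ are functions $F:G\to V$ with $F(gk)=\tau(k)^{-1}F(g)$. We write $C^\infty(G,\tau)$ and $L^2(G,\tau)$ for the spaces of smooth and of square integrable sections, and $\boldsymbol D^\tau$ for the algebra of invariant differential operators.

\subsection{Poisson transform}
Let $\cV$ be an irreducible $(\mathfrak g,K)$-module containing $\tau$. Evaluation at the identity gives
\[
\Hom_{\mathfrak g,K}(\cV,C^\infty(G,\tau))\simeq\Hom_K(\cV,V).
\]
This is an irreducible $\boldsymbol D^\tau$-module, and it determines $\cV$ up to equivalence (\cite{LM}, \cite[\S3.5]{Wal}).

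Let $\pi$ be an irreducible tempered representation containing $\tau$, and let $\mathcal J_\pi\subset\boldsymbol D^\tau$ be the annihilator of $\Hom_K(\cH_\pi,V)$. Define
\[
\cE_\pi=\{F\in C^\infty(G,\tau)\mid DF=0\text{ for all }D\in\mathcal J_\pi\}.
\]
If $\boldsymbol D^\tau$ is commutative, for example if $\tau$ is small, this is a joint eigenspace in the usual sense. The Poisson transform is
\[
\cP_\pi:\cH_\pi\otimes\Hom_K(\cH_\pi,V)\to\cE_\pi,\qquad\cP_\pi(v\otimes t)(g)=t(\pi(g^{-1})v).
\]
For the minimal principal series it is the usual Poisson integral of $L^2$ sections over $G/P_0$. We give $\Hom_K(\cH_\pi,V)$ the Hilbert--Schmidt norm. If $\{e_j\}$ is an orthonormal basis of $V$, the components of $\cP_\pi(v\otimes t)(g)$ are $\ip v{\pi(g)t^*e_j}$. So for each $\xi$ there are operators $T_j$ of finite rank with
\begin{equation}\label{eq:comp}
|\cP_\pi\xi(g)|^2=\sum_j|\tr(T_j\pi(g))|^2,\qquad\sum_j\|T_j\|_2^2=\|\xi\|^2 .
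\end{equation}

\begin{thm}\label{thm:range}
For $F\in\cE_\pi$ the following conditions are equivalent.
\begin{enumerate}
\item $F=\cP_\pi\xi$ for some $\xi\in\cH_\pi\otimes\Hom_K(\cH_\pi,V)$.
\item $\displaystyle\sup_{x\in G,\,R\ge1}R^{-d_\pi}\int_{xB_R}|F|^2dg<\infty$.
\item $\displaystyle\liminf_{R\to\infty}R^{-d_\pi}\int_{B_R}|F|^2dg<\infty$.
\end{enumerate}
If they hold, then $\xi$ is unique and for every $x\in G$
\begin{equation}\label{eq:limP}
\lim_{R\to\infty}R^{-d_\pi}\int_{xB_R}|F|^2dg=\kappa_\pi\|\xi\|^2 .
\end{equation}
\end{thm}

\begin{proof}
Left translation of $\cP_\pi\xi$ changes $\xi$ by a unitary operator. So (1) implies (2) and \eqref{eq:limP}, by \eqref{eq:comp} and Theorem~\ref{thm:main}. In particular $\cP_\pi$ is injective. Clearly (2) implies (3).

Assume (3), and choose $R_n\to\infty$ with $\int_{B_{R_n}}|F|^2dg\le CR_n^{d_\pi}$. Suppose first that $F$ is $K$-finite under left translation. The center of the enveloping algebra acts on $\cE_\pi$ by scalars, so $F$ generates an admissible $(\mathfrak g,K)$-module $\cV\subset\cE_\pi$ of finite length. By \cite[Theorem~1]{HC66}, $F=\varphi_0*F$ for some $\varphi_0\in C_c^\infty(G)$. Hence every $F_1\in\cV$ has the form $\varphi*F$ with $\varphi\in C_c^\infty(G)$, and therefore
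\[
\int_{B_{R_n/2}}|F_1|^2dg=O(R_n^{d_\pi}).
\]
Put $\chi_n(g)=\max(0,1-2|g|/R_n)$ and
\[
b_n(F_1,F_2)=R_n^{-d_\pi}\int_G\chi_n(g)\ip{F_1(g)}{F_2(g)}\,dg\qquad(F_1,F_2\in\cV).
\]
Since $\cV$ has countable dimension, a subsequence of $b_n$ converges pointwise to a $K$-invariant positive semidefinite form $b$. By \eqref{eq:convex}, the left derivative of $\chi_n$ along $X\in\mathfrak g$ is $O(R_n^{-1})$. Integration by parts gives
\[
b_n(XF_1,F_2)+b_n(F_1,XF_2)=O(R_n^{-1}),
\]
so $b$ is also $\mathfrak g$-invariant.

Let $\cV'$ be an irreducible submodule of $\cV$. Its inclusion into $C^\infty(G,\tau)$ is a nonzero element of $\Hom_K(\cV',V)$ annihilated by $\mathcal J_\pi$. As $\boldsymbol D^\tau/\mathcal J_\pi$ is a full matrix algebra, $\cV'$ is the Harish-Chandra module of $\pi$, and the inclusion is $v\mapsto\cP_\pi(v\otimes t)$ for some $t$. Since $\chi_n\ge\frac12$ on $B_{R_n/4}$, \eqref{eq:limP} shows that $b$ is positive definite on $\cV'$. The radical of $b$ is thus a submodule with no irreducible submodule, and so it is zero. Hence $\cV$ is unitarizable and is the sum of its irreducible submodules. Each of these lies in the image of $\cP_\pi$, and so does $F$.

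For general $F$, let $F_\delta$ $(\delta\in\hat K)$ be its isotypic components under left translation. They belong to $\cE_\pi$ and are mutually orthogonal on each $B_R$. By the case just treated, $F_\delta=\cP_\pi\xi_\delta$ with $\xi_\delta$ of type $\delta$. By \eqref{eq:limP} and Fatou's lemma,
\[
\kappa_\pi\sum_\delta\|\xi_\delta\|^2\le\liminf_{R\to\infty}R^{-d_\pi}\int_{B_R}|F|^2dg<\infty .
\]
Thus $\xi=\sum_\delta\xi_\delta$ exists, and $\cP_\pi\xi$ has the same isotypic components as $F$.
\end{proof}

\subsection{Uniform estimate}
Strichartz's conjectures also require a bound that is uniform in the spectral parameter. We return to the notation of \S\ref{ss:dens}, taking $\sigma$ trivial on $A_L$.

\begin{lem}\label{lem:unif}
There is a constant $C$ such that, for all $\lambda\in\fa_L$, all $R>0$, and all $T$ of finite rank,
\[
\int_{B_R}|c_{T,\lambda}|^2dg\le CR^r\|T\|_2^2\prod_{\alpha\in\varSigma_P}w_\alpha\bigl(|\ip\alpha\lambda|+R^{-1}\bigr)^{-1}.
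\]
In particular, $\mu(\lambda)\int_{B_R}|c_{T,\lambda}|^2dg\le C'R^r\|T\|_2^2$.
\end{lem}

\begin{proof}
We may assume $r>0$. Choose an integer $n$ with $2n\ge a_\alpha,b_\alpha$ for all $\alpha$. By \eqref{eq:w}, $w_\alpha(t)$ is nondecreasing and $t^{-2n}w_\alpha(t)$ is nonincreasing for $t>0$. Hence
\[
(|t|/s)^{2n}w_\alpha(s)\le\max(1,|t|/s)^{2n}w_\alpha(t)\qquad(t\in\mathbb R,\ s>0).
\]
Put $s_\alpha=|\ip\alpha\lambda|+R^{-1}$ and $p(\nu)=\prod_\alpha(\ip\alpha\nu/s_\alpha)^n$. Since $|\ip\alpha\nu|/s_\alpha\le1+|\alpha|R|\nu-\lambda|$ and $\hat\beta$ decreases rapidly, we get
\[
|p(\nu)\hat\beta(R(\nu-\lambda))|^2\prod_\alpha w_\alpha(s_\alpha)\le C\mu(\nu)\qquad(\nu\in\fa_L).
\]
Take $f$ and $F$ as in \eqref{eq:F}, and put $\Phi(\nu)=p(\nu)\hat\beta(R(\nu-\lambda))F(\nu)$. By \eqref{eq:FHS} and the global form of \eqref{eq:pl2},
\begin{equation}\label{eq:u1}
\int_{\fa_L}|\Phi|^2d\nu\le C\|T\|_2^2\|f\|^2\prod_\alpha w_\alpha(s_\alpha)^{-1}.
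\end{equation}

Fix a unit vector $H_0\in\fa_P^+$. The function $\Phi$ is the Fourier transform of a function supported in $2R\,\cC_L$. So it is entire, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:u2}
|\Phi(\lambda+zH_0)|^2\le CR^r\int_{\fa_L}|\Phi|^2d\nu\qquad(z\in\mathbb C,\ |z|=R^{-1}).
\end{equation}
By Jensen's formula, the mean of $\log|\ip\alpha{\lambda+zH_0}|$ over this circle is
\[
\log\max\bigl(|\ip\alpha\lambda|,\ip\alpha{H_0}/R\bigr).
\]
So the mean of $\log|p(\lambda+zH_0)|$ is bounded below independently of $\lambda$ and $R$. The function $\Phi/p$ is entire and has the value $F(\lambda)$ at $\lambda$. Subharmonicity of $\log|\Phi/p|$ therefore gives
\[
|F(\lambda)|\le C\max_{|z|=1/R}|\Phi(\lambda+zH_0)|.
\]
Combine this with \eqref{eq:u1} and \eqref{eq:u2}, and take for $f$ the restriction of $\overline{c_{T,\lambda}}$ to $B_R$. The last assertion follows from the monotonicity of $w_\alpha$.
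\end{proof}

\subsection{Plancherel formula}
Up to conjugacy, only finitely many pairs $(L_j,\sigma_j)$ with $\sigma_j$ trivial on $A_{L_j}$ give induced representations containing $\tau$. We attach the index $j$ to the corresponding objects. Let $\Lambda_j$ be a fundamental domain for $W_{\sigma_j}$ in $\fa_{L_j}$, with the non-generic points removed. It is a single point of mass one if $L_j=G$. For $\lambda\in\Lambda_j$ and $\pi=I_{j,\lambda}$, write $\cE_{j,\lambda}=\cE_\pi$ and $\cP_{j,\lambda}=\cP_\pi$. In this case
\begin{equation}\label{eq:generic}
d_\pi=r_j,\qquad\kappa_\pi=\vol(\cC_{L_j})/\mu_j(\lambda).
\end{equation}

By Harish-Chandra's Plancherel theorem, the sections $f\in L^2(G,\tau)$ correspond bijectively to the measurable families $\xi_j(\lambda)\in\cH_j\otimes\Hom_K(\cH_j,V)$ that are square integrable for $\mu_j(\lambda)d\lambda$. The correspondence is given, in the $L^2$ sense, by
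\begin{gather}
f=\sum_j\int_{\Lambda_j}f_{j,\lambda}\,d\lambda,\qquad f_{j,\lambda}=\mu_j(\lambda)\cP_{j,\lambda}\xi_j(\lambda),\notag\\
\|f\|^2=\sum_j\int_{\Lambda_j}\|\xi_j(\lambda)\|^2\mu_j(\lambda)d\lambda .\label{eq:HCpl}
\end{gather}
We call $f_{j,\lambda}$ the spectral components of $f$. For any jointly measurable family $F_{j,\lambda}\in\cE_{j,\lambda}$, put
\[
\mathcal N(x,R)=\sum_j\frac1{\vol(R\,\cC_{L_j})}\int_{\Lambda_j}\int_{xB_R}|F_{j,\lambda}(g)|^2dg\,d\lambda .
\]
Neither a density nor a boundary value appears in this expression.

\begin{thm}\label{thm:planch}
There is a constant $C$, depending only on $G$ and $\tau$, with the following properties.
\begin{enumerate}
\item For all $j$, all $\lambda\in\Lambda_j$, and all $\xi$,
\[
\frac{\|\xi\|^2}{\mu_j(\lambda)}\le\sup_{x\in G,\,R>0}\frac1{\vol(R\,\cC_{L_j})}\int_{xB_R}|\cP_{j,\lambda}\xi|^2dg\le C\frac{\|\xi\|^2}{\mu_j(\lambda)} .
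\]
\item A jointly measurable family $F_{j,\lambda}\in\cE_{j,\lambda}$ agrees almost everywhere with the spectral components of some $f\in L^2(G,\tau)$ if and only if $\sup_{x,R}\mathcal N(x,R)<\infty$. In that case, for every $y\in G$,
\[
\|f\|^2=\lim_{R\to\infty}\mathcal N(y,R)\le\sup_{x\in G,\,R>0}\mathcal N(x,R)\le C\|f\|^2 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
In (1), the first inequality follows from \eqref{eq:limP} and \eqref{eq:generic}, and the second from \eqref{eq:comp} and Lemma~\ref{lem:unif}. If $F_{j,\lambda}=f_{j,\lambda}$, then (1) and \eqref{eq:HCpl} give the upper bound in (2). The limit follows from \eqref{eq:limP} by dominated convergence.

Conversely, suppose that $\mathcal N$ is bounded. By Fatou's lemma, $F_{j,\lambda}$ satisfies condition (3) of Theorem~\ref{thm:range} for almost every $\lambda$. Hence $F_{j,\lambda}=\mu_j(\lambda)\cP_{j,\lambda}\xi_j(\lambda)$ for a unique $\xi_j(\lambda)$. The polarized form of \eqref{eq:limP} shows that $\xi_j$ is measurable. By \eqref{eq:limP} and Fatou's lemma again, the right hand side of \eqref{eq:HCpl} is finite. So the family comes from some $f\in L^2(G,\tau)$.
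\end{proof}

\section{The case of $G_2$}

Let $G$ be the simply connected split real group of type $G_2$, and let $\tau$ be the two-dimensional small $K$-type called $\pi_2$ in \cite{OS}. In this section $\pi$ denotes the number, and we use the parameters and measures of \cite{OS}. Thus $\alpha_1$ and $\alpha_2$ are the short and the long simple root, and $\lambda_\alpha=\ip\lambda{\alpha^\vee}$. The joint eigenspaces $\cE_\lambda$ are indexed by $\lambda\in\fa^*_{\mathbb C}$ modulo $W$.

By the Plancherel formula of \cite[\S3]{OS}, the spectrum of $\tau$-spherical functions has two parts. The first consists of the $\lambda$ with $\lambda_\alpha=iy_\alpha$, $y_\alpha\in\mathbb R$. Its density is
\[
|c(\lambda)|^{-2}=2^{-8}\pi^2\prod_{\alpha>0}y_\alpha\tanh\pi y_\alpha .
\]
The second is the line $\lambda_{2\alpha_1+\alpha_2}=-\frac12$, $\lambda_{\alpha_2}=iy$, on which $y$ and $-y$ are identified. It carries the measure
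\[
\frac{|\alpha_1||\alpha_2|}{8\pi}\,q(y)\,dy\quad(y>0),\qquad
q(y)=2^{-17}\pi(36y^2+1)(4y^2+1)\,y\tanh\pi y .
\]
On this line the induction parameter is the imaginary part $y\alpha_2/2$ of $\lambda$. The measure $d\lambda$ of \S\ref{ss:not} is therefore $|\alpha_2|\,dy/4\pi$, and the density is $\frac12|\alpha_1|q(y)$. In \cite{OS} a spherical function is identified with a scalar function on $\fa$. Taking traces at the identity shows that the Plancherel density of $G$ is $\dim\tau=2$ times these densities.

For $\lambda$ in the spectrum, let $U_\lambda$ be the corresponding irreducible tempered representation. It contains $\tau$ once. Let $t$ be the orthogonal projection onto this $K$-type, so that $\|t\|_2^2=2$. The two factors $2$ cancel in \eqref{eq:limP}, and Theorem~\ref{thm:range} takes the following form.

\begin{cor}
On the first part of the spectrum, put $d_\lambda=2$, $4$, or $14$, according as $\lambda$ is regular, lies on exactly one wall, or is zero. On the second part, put $d_\lambda=1$ if $y\ne0$ and $d_\lambda=3$ if $y=0$. Then $F\in\cE_\lambda$ satisfies $\int_{B_R}|F|^2dg=O(R^{d_\lambda})$ if and only if $F(g)=t(U_\lambda(g^{-1})v)$ for a vector $v$ in the Hilbert space of $U_\lambda$. For such $F$,
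\[
\lim_{R\to\infty}\frac1{R^{d_\lambda}}\int_{B_R}|F|^2dg=
\begin{cases}
\dfrac{2^8\,\|v\|^2}{\pi\prod_{\alpha>0}y_\alpha\tanh\pi y_\alpha}&(d_\lambda=2),\\[3ex]
\dfrac{2^{19}\,\|v\|^2}{\pi|\alpha_1|(36y^2+1)(4y^2+1)\,y\tanh\pi y}&(d_\lambda=1).
\end{cases}
\]
\end{cor}

Thus the spectrum found in \cite{OS} as a residue can be recognized from the differential equations alone. Apart from $y=0$, its points are exactly the points of the spectrum at which there is a nonzero eigensection whose squared $L^2$ norm on balls grows linearly, and the slope determines the Plancherel density.

\end{document}
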